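\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}
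\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Generic blow-up for cold ions]{Generic finite time blow-up for the 3D pressureless Euler-Poisson equations of ion dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small, localized and irrotational perturbations of the constant state of the 3D pressureless ionic Euler-Poisson equations are known to be global and to scatter. We prove that this behavior is exceptional: the data with a global solution form a nowhere dense subset of the Sobolev phase space. There are smooth, neutral, compactly supported perturbations of any small size $\delta$ whose density blows up, in a stable way, before the time $C\delta^{-1}\log(1/\delta)$. This time is optimal up to the logarithm. As a consequence, the uniform global bounds known in the high Mach number limit fail for flows with vorticity.

The mechanism is the capture of a short ion wave at a stagnation point of a weak vortex ring. We control the nonlinear stage by a null structure in Lagrangian variables and by analyticity along the wave fronts.
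\end{abstract}

\maketitle

\section{Introduction}

When the electrons of a plasma are in thermal equilibrium, the ions move as a compressible fluid in the self-consistent electric field. In normalized variables the equations are
\begin{equation}\label{IEP}
\left\{
\begin{array}{l}\partial_t n+\dv(nu)=0,\\[1mm]
n(\partial_t u+u\cdot\nabla u)=-\varepsilon\nabla \mathsf P(n)-n\nabla\phi,\\[1mm]
\Delta\phi=e^{\phi}-n.
\end{array}\right.\tag{iEP}
\end{equation}
Here $x\in\R^3$, $n>0$ is the ion density, $u$ is the velocity and $\phi$ is the electric potential. The pressure law $\mathsf P$ is smooth, and $\varepsilon\ge0$ is the inverse square of the Mach number. We prescribe $(n,u)|_{t=0}=(n_0,u_0)$, tending to the equilibrium $(1,0)$ at infinity. Except in Theorem \ref{thm3}, we study the pressureless, or cold ion, case $\varepsilon=0$.

\subsection{Literature review}
Small solutions of the compressible Euler equations may blow up, as shown by Sideris \cite{Sid}. Guo \cite{G} discovered that the electric field prevents this for small irrotational electron flows. Guo and Pausader \cite{GP} proved the corresponding result for \eqref{IEP} with $\varepsilon=1$. The pressureless case was settled in 2026, independently by Song \cite{Song} and by Ertzbischoff, Jurja and Widmayer \cite{EJW}. Song also obtained bounds uniform in $\varepsilon\in[0,1]$ and justified the limit $\varepsilon\to0$ for all times.

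All these global results concern irrotational flows. For vorticity of size $\delta$, Ionescu and Lie \cite{IL} proved a lower bound $c/\delta$ for the lifespan in the Euler-Maxwell system; see also Sun \cite{Sun}. Such bounds do not say what happens afterwards.

Singularities for cold ions have been studied in one dimension by Bae, Choi and Kwon \cite{BCK} and by Bae, Kim and Kwon \cite{BKK}. Rozanova \cite{Ro} proved blow-up for almost all radial solutions of the 3D cold electron model. That model has no dispersion, unlike \eqref{IEP}. We know of no earlier blow-up result for small localized solutions of \eqref{IEP} in $\R^3$.

Our aim is to decide whether the stability found in \cite{EJW,Song} extends to general perturbations. The answer is negative, and it is negative near every global solution.

\subsection{Main results}
For an integer $s$ we put $\cH^s=H^{s-1}\times H^s$ and $\|F\|_{\cH^s_\beta}=\|\langle x\rangle^\beta F\|_{\cH^s}$, and we define $H^s_\beta$ in the same way. The phase space is
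$$\cP^s=\{(n,u):\ (n-1,u)\in\cH^s,\ \inf n>0\},\qquad s\ge4 .$$
By Lannes, Linares and Saut \cite{LLS}, each datum in $\cP^s$ generates a unique maximal solution in $C([0,T^*);\cP^s)$. We say that the solution \emph{collapses} if $T^*<\infty$, the velocity stays bounded, and
$$\|n(t)\|_{L^\infty}\to\infty,\qquad (T^*-t)\sup_x\,(-\dv u(t,x))\to1\qquad\text{as }t\to T^*.$$
Our first result is the instability of the equilibrium.

\begin{thm}\label{thm1}
Let $\varepsilon=0$, $s\ge4$ and $0\le\beta<\frac32$. There is $C>0$ such that for every sufficiently small $\delta>0$ there are data with
$$(n_0-1,u_0)\in C_c^\infty(\R^3),\qquad \int(n_0-1)\,dx=0,\qquad \|(n_0-1,u_0)\|_{\cH^s_\beta}\le\delta,$$
whose solution collapses at a time
$$C^{-1}\delta^{-1}\le T^*\le C\delta^{-1}\log(1/\delta).$$
\end{thm}

The second result says that blow-up is generic. It requires neither smallness nor symmetry.

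\begin{thm}\label{thm2}
Let $\varepsilon=0$ and $s\ge4$. There is an open set $\cU\subset\cP^s$ of data whose solutions collapse. It contains the data of Theorem \ref{thm1}, and every datum with $T^*=\infty$ lies on its boundary. In particular, $T^*<\infty$ on an open and dense subset of $\cP^s$.
\end{thm}

Finally we return to the high Mach number limit.

\begin{thm}\label{thm3}
Fix data as in Theorem \ref{thm1}. There is no sequence $\varepsilon\to0$ along which the solutions of \eqref{IEP} with these data exist on $[0,T^*]$ with $(n^\varepsilon-1,u^\varepsilon)$ uniformly bounded in $\cH^4$.
\end{thm}

\begin{rem}
We add some comments on these statements.
\begin{itemize}
\item For $s$ large and $\beta$ close to $\frac32$, the norm of $\cH^s_\beta$ controls the norms of the data in \cite[Theorems 1.1 and 1.2]{Song}. Those theorems are proved in the irrotational setting. Theorems \ref{thm1} and \ref{thm3} show that this restriction cannot be removed from either of them.
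\item The lower bound for $T^*$ holds for all data of size $\delta$. Thus the shortest lifespan of such data is determined up to a logarithm.
\item The density in Theorem \ref{thm2} refers to the unweighted topology, since we place the perturbation far away. We do not claim blow-up for a fixed $\varepsilon>0$.
\end{itemize}
\end{rem}

\subsection{Sketch of proof}
The dispersion relation of cold ions is $|\xi|/\langle\xi\rangle$, so short waves have the small group velocity $\langle\xi\rangle^{-3}$. Even a very weak vortex carries them along. At a hyperbolic stagnation point their wavenumber grows exponentially, while their amplitude is unchanged. This is the \emph{wave capture} described by B\"uhler and McIntyre \cite{BM} for internal gravity waves. We turn it into a blow-up proof in four steps.

(1) We construct a smooth vortex ring of strength $\delta$, which solves \eqref{IEP} to all orders and has no exponentially growing axisymmetric mode. It is close to Hill's vortex. Here we draw on Norbury \cite{No}, Ni \cite{Ni} and the energy method of Wan \cite{Wan}. Smooth incompressible rings near Hill's vortex were also constructed by Radu and Stevenson \cite{RS}.

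(2) We add a wave of amplitude $\alpha\ll\delta$. The ring presses it against the closed stream surface $\Sigma$ surrounding the core. Its normal derivatives grow like $e^{a\delta t}$, and its tangential derivatives at most like $e^{a\delta t/2}$. An expansion in the manner of Grenier \cite{Gr} follows the wave until its gradient is a small power of $\alpha$.

(3) The main difficulty comes next. The gradient stays of order one during about $1/\delta$ oscillations, so energy estimates lose a factor $e^{C/\delta}$. No expansion of finite order can absorb this. We use Dawson's observation \cite{Da} that planar cold plasma oscillations are linear in Lagrangian variables. In 3D the main nonlinear terms are Jacobians, as in \cite{ZF}, and each contains a tangential derivative. Tangential analyticity, encoded by a parameter trick as in \cite{An}, then gives an exponentially accurate approximate solution.

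(4) Once the density is large, a Riccati argument gives blow-up.

Section 2 contains the blow-up criterion, the ring and the linear estimates. Sections 3, 4 and 5 prove the three theorems. The Appendix contains the stability and regularization lemmas.

\section{Preliminary}

We write $\|\cdot\|_p$ for the $L^p$ norm and $J=(1-\Delta)^{1/2}$. The projection onto gradients is $\mathbb Q$, and $\mathbb P=I-\mathbb Q$. Solutions conserve the energy
$$\mathcal E=\int\Big(\tfrac12n|u|^2+\tfrac12|\nabla\phi|^2+(\phi-1)e^\phi+1\Big)dx,$$
and the maximum principle gives $\inf n\le e^\phi\le\sup n$. By \eqref{energy}, a solution can be continued as long as $\|n\|_\infty+\|\nabla u\|_\infty$ is bounded.

\subsection{A blow-up criterion}
Put $\Lambda=\sup(-\dv u)$ and $\cY=2+\mathcal E+\|n\|_\infty+\|\nabla n\|_4+\|\nabla^2u\|_4$. We call a state \emph{supercritical} if
\begin{equation}\label{super}
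\Lambda>\Lambda_*,\qquad \|n\|_\infty,\ \|\nabla u\|_\infty<\Lambda^{9/8},\qquad\|\adj\nabla u\|_\infty<\Lambda^{3/2},\qquad\log\cY<\Lambda^{1/6},
\end{equation}
where $\Lambda_*$ is a large absolute constant and $\adj$ is the adjugate matrix. These conditions are open in $\cH^3$. We define $\cU$ as the set of data whose solution is supercritical at some time. It is open by Lemma \ref{stability}.

\begin{lem}\label{criterion}
A solution which is supercritical at time $t_0$ remains so, and it collapses at a time $T^*\le t_0+1$. Moreover $\log\cY=O(\Lambda^{1/8})$ as $t\to T^*$.
\end{lem}

\begin{proof}
We work on an interval where \eqref{super} holds. Since $|\Delta\phi|\le\|n\|_\infty$, we have $\|\nabla\phi\|_4\lesssim\cY$ and $\|\nabla^3\phi\|_4\lesssim\Lambda^{9/8}\cY$. Therefore
$$\|\nabla^2\phi\|_\infty\lesssim1+\|\Delta\phi\|_\infty\log(2+\|\nabla\phi\|_2+\|\nabla^3\phi\|_4)\lesssim\Lambda^{31/24}.$$
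The $L^4$ estimates for the differentiated equations give $(\log\cY)'\lesssim\Lambda^{9/8}$.

Let $M=\nabla u$, $d=\operatorname{tr}M$ and $M^\sharp=\adj M$. Along trajectories $\dot n=-dn$ and $\dot M=-M^2-\nabla^2\phi$. The Cayley-Hamilton theorem gives $M^2=dM+M^\sharp-(\operatorname{tr}M^\sharp)I$. Using also $|\det M|\lesssim|M^\sharp|^{3/2}$, we get
\begin{align*}
\dot M&=-dM+O(\Lambda^{3/2}),\\
\dot M^\sharp&=-dM^\sharp+(\det M)I+O(|M||\nabla^2\phi|)=-dM^\sharp+O(\Lambda^{29/12}).
\end{align*}
Taking the trace yields $\Lambda'=\Lambda^2+O(\Lambda^{3/2})$ almost everywhere. So $\Lambda$ increases. Since $-d\le\Lambda$, in each of the other inequalities of \eqref{super} the right side grows faster than the left side. Hence \eqref{super} persists. It follows that $T^*\le t_0+1$, $\Lambda\to\infty$, $(T^*-t)\Lambda\to1$ and $\log\cY=O(\Lambda^{1/8})$.

From $\dot d\le-d^2+C\Lambda^{3/2}$ we get $d\lesssim\Lambda^{3/4}$, with a constant depending on the solution. This is integrable in time, so $n$ is bounded below. Then $|(M/n)^{\textstyle\cdot}|\lesssim\Lambda^{3/2}$, whence $|M|\lesssim n\Lambda^{1/2}$ and $\|n\|_\infty\gtrsim\Lambda^{1/2}$. Finally $\|\nabla\phi\|_\infty\lesssim\|\nabla\phi\|_2^{2/5}\|\Delta\phi\|_\infty^{3/5}\lesssim\Lambda^{27/40}$ is integrable, so $u$ is bounded.
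\end{proof}

\subsection{The vortex ring}
Let $(r,\theta,x_3)$ be cylindrical coordinates. We regard $v(r,x_3)$ also as a function of $y\in\R^5$, with $r=|(y_1,\dots,y_4)|$ and $y_5=x_3$. Then $dy$ is a constant multiple of $r^2dx$. The field
$$\curl(rv\,e_\theta)=-r\partial_3v\,e_r+(2v+r\partial_rv)e_3$$
has the first integral $r^2v$ and the vorticity $-r\Delta_5v\,e_\theta$. The Biot-Savart law reads
$$\cB q:=\curl(-\Delta)^{-1}(rq\,e_\theta)=\curl(rw\,e_\theta),\qquad-\Delta_5w=q.$$
Hill's vortex is given by $v_H=\frac32(1-|y|^2)$ for $|y|\le1$ and $v_H=|y|^{-3}-1$ for $|y|\ge1$. It solves $-\Delta_5v_H=15\cdot\mathbf 1_{v_H>0}$. Put $f(\psi)=15f_*(\psi/\kappa)$, where $f_*$ is smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\begin{lem}\label{hill}
For small $\kappa$ there is a smooth solution of $-\Delta_5v_0=f(r^2v_0)$, even in $x_3$ and tending to $-1$ at infinity, such that $v_0\to v_H$ in $C^1$ as $\kappa\to0$. Put $\psi_0=r^2v_0$ and $\Theta=r^2f'(\psi_0)$. For $w(r,x_3)\in\dot H^1(\R^5)$ the following hold.

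(1) If $w$ is even in $x_3$ and $-\Delta_5w=\Theta w$, then $w=0$.

(2) Suppose that $q=-\Delta_5w$ is supported in $\{v_0>0\}$, that $\int q\,dy=0$, and that $\int|\nabla w|^2dy\le\int\Theta|w|^2dy$. Then $w$ is a multiple of $\partial_3v_0$.
\end{lem}

\begin{proof}
Write $y=\varrho\omega$ with $|\omega|=1$. Call a family of measures $d\mu_\omega(\varrho)d\omega$ on $\{\frac12\le\varrho\le2\}$ radially bounded if the total variations of the $\mu_\omega$ are uniformly bounded. The Newton potentials of such a family are bounded in $C^{3/4}$. They therefore tend to zero in $C^{1/2}(\bar B_2)$ if the measures tend weakly to zero.

Let $dS$ be the surface measure of the unit sphere. The operator $Lw=(-\Delta_5)^{-1}(5w\,dS)$ is compact on $C^{1/2}(\bar B_2)$. On spherical harmonics of degree $l$ it acts by $5/(2l+3)$. So $I-L$ is invertible on functions of $(r,x_3)$ which are even in $x_3$.

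Let $\kappa=\varsigma^{10}$ and $\|w\|_{C^{1/2}}\le\varsigma$. Consider on $B_2$ the function $g=f(r^2(v_H+w))-15\cdot\mathbf 1_{B_1}$. The set $\{r\le\kappa^{1/4}\}$ has measure $O(\kappa)$, so it contributes $O(\varsigma^2)$ to the potential of $g$ in $C^{1/2}$. Away from this set, $g$ lives within $O(\varsigma)$ of the unit sphere. Since $\partial_\varrho v_H=-3$ on the sphere, the integral of $g$ across this layer is $5w(\omega)+O(\varsigma^{3/2})$. Hence $(-\Delta_5)^{-1}g=Lw+o(\varsigma)$ in $C^{1/2}$, uniformly in $w$. By Schauder's theorem the map $w\mapsto(I-L)^{-1}((-\Delta_5)^{-1}g-Lw)$ has an even fixed point. The function $v_0=v_H+(-\Delta_5)^{-1}g$ is negative outside $B_2$, so it solves the equation on $\R^5$. Elliptic regularity gives its smoothness and the $C^1$ convergence.

On its support $\Theta\lesssim1/v_0$. Thus, away from a fixed thin shell around the unit sphere, $\Theta$ is bounded and tends to zero almost everywhere. Inside the shell $-\partial_\varrho\psi_0\sim r^2$. So there $\Theta\,dy$ is radially bounded and tends weakly to $5\,dS$. The forms $\int\Theta|w|^2$ are uniformly bounded on $H^{3/4}(B_2)$. Consequently they converge to $5\int|w|^2dS$ in the norm of forms on $\dot H^1$. On functions of $(r,x_3)$ the limit has the simple eigenvalues $\frac53,1,\frac57,\dots$. For $\kappa>0$ the eigenvalue near $1$ is exactly $1$, with the odd eigenfunction $\partial_3v_0$. This proves (1).

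In (2), $w$ is orthogonal in $\dot H^1$ to $\min\{1,(\varrho_\kappa/|y|)^3\}$, where $\{v_0>0\}\subset B_{\varrho_\kappa}$ and $\varrho_\kappa\to1$. This even function converges to the first eigenfunction of the limit form. Hence $\int(|\nabla w|^2-\Theta|w|^2)$ is positive definite on the orthogonal complement of this function and $\partial_3v_0$. Since $\partial_3v_0$ is in the kernel of the form, (2) follows.
\end{proof}

We fix a small $\kappa$ and put $V_0=\curl(rv_0e_\theta)$. Then $V_0+2e_3=O(|x|^{-3})$. The zeros of $V_0$ are close to those of Hill's vortex, which are an elliptic circle and the two poles. Near that circle $v_0-v_H$ is harmonic, so it is small in $C^2$. Near the poles $\partial_3v_0\ne0$. Thus the zeros of $V_0$ are an elliptic circle and two points $x_\pm$ on the axis, where $v_0=0$ and
\begin{equation}\label{saddle}
\nabla V_0(x_\pm)=\pm\operatorname{diag}(a/2,a/2,-a),\qquad a=-2\partial_3v_0(x_+)>0.
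\end{equation}
By Galilean invariance we may work in the frame of the ring, in which the velocity at infinity is $-2\delta e_3$.

\begin{lem}\label{ring}
For small $\delta$ there are smooth axisymmetric $\bar n,\bar v,\bar\phi$ such that $\bar u=\delta\bar n^{-1}\curl(r\bar ve_\theta)$ satisfies
$$\dv(\bar n\bar u)=0,\qquad\bar u\cdot\nabla\bar u+\nabla\bar\phi=0,\qquad\curl\bar u=r\bar n\bar q\,e_\theta,\quad\text{where }\bar q=\delta f(r^2\bar v).$$
In every $H^k_\beta$ with $0\le\beta<\frac32$ we have
$$\bar n-1,\ \bar\phi=O(\delta^2),\qquad\bar u-\delta V_0=O(\delta^3),\qquad\Delta\bar\phi-e^{\bar\phi}+\bar n=O(\delta^\infty).$$
\end{lem}

\begin{proof}
Let $n$ be axisymmetric, even in $x_3$ and close to $1$. We seek $\fm=\curl(rve_\theta)$ with $v$ even, $\fm+2e_3\in H^k_\beta$ and
$$\fm+2e_3=\mathbb P\big((1-1/n)\fm\big)+\cB\big(nf(r^2v)\big),\qquad v=\int_0^1\fm_3(\sigma x_1,\sigma x_2,x_3)\,\sigma\,d\sigma.$$
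The right side is a smooth map into $H^k_\beta$ for $k\ge2$. Indeed, $\langle x\rangle^{2\beta}$ is an $A_2$ weight, and $\cB q=O(|x|^{-3})$ for compactly supported $q$. At $(n,\fm)=(1,V_0)$ the linearization in $\fm$ is the identity minus a compact operator. It is injective by Lemma \ref{hill}(1). The implicit function theorem gives $\fm$ as a smooth function of $n$, with $\curl(\fm/n)=rnf(r^2v)e_\theta$. Then $V=\fm/n$ satisfies
$$V\cdot\nabla V+\nabla\Pi=0,\qquad\Pi=2-\tfrac12|V|^2-\int_0^{r^2v}f.$$
The map $n\mapsto e^{\delta^2\Pi}-\delta^2\Delta\Pi$ has Lipschitz constant $O(\delta^2)$ from $1+H^{k+2}_\beta$ to $1+H^k_\beta$. We iterate it from $n=1$ and set $\bar u=\delta V$, $\bar\phi=\delta^2\Pi$. After $i$ steps the error in the Poisson equation is $O(\delta^{2i+2})$. It remains to let $i\to\infty$ slowly as $\delta\to0$.
\end{proof}

We now fix the parameters. Let $N=N(\delta)\le\log(1/\delta)$ tend to infinity so slowly that, with $\alpha=\delta^N$, the error in Lemma \ref{ring} is $O(\alpha^\infty)$. Set
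$$\lambda=\alpha^{-1/(10s)},\qquad K(t)=\lambda e^{a\delta t},\qquad R(t)=\lambda e^{a\delta t/2}.$$
We consider times $0\le t\le T$, where $K(T)=\alpha^{-2}$. Thus $T\lesssim\delta^{-1}\log(1/\alpha)$. We write $A\lessapprox B$ if, for every $\gamma>0$, we have $A\le\alpha^{-\gamma}B$ when $\delta$ is small enough. In particular $\delta^{-1}\lessapprox1$ and $T\lessapprox1$.

\subsection{Transport estimates}
Let $\Phi_t$ be the flow of $\bar u$ and $D=\partial_t+\bar u\cdot\nabla$. The closed surface $\Sigma=\{\bar v=0\}$ is invariant, and $|\nabla\bar v|+|\bar v|\gtrsim1$. The smooth vector fields $X$ tangent to $\Sigma$ correspond to the sections of the rank three bundle
\begin{equation}\label{bundle}
\{(X,\sigma)\in\R^3\times\R:\ X\cdot\nabla\bar v=\sigma\bar v\}.
\end{equation}
Projecting the standard basis of $\R^4$ orthogonally onto the fibers gives tangent fields $Z_1,\dots,Z_4$, bounded with all derivatives. At each point, every unit vector orthogonal to $\nabla\bar v$ is a combination of the $Z_l$ with bounded coefficients.

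Let $\cZ^I$ denote a product of $|I|$ operators chosen among $K(t)^{-1}\partial_i$ and $R(t)^{-1}Z_l$. We put
$$\|F\|_{k,p,t}=\sum_{|I|\le k}\|\cZ^IF\|_p .$$

\begin{lem}\label{transport}
Given $k$, $p$ and $\gamma>0$, for small $\delta$ and $0\le t'\le t$ we have
$$\|F\circ\Phi_{t'-t}\|_{k,p,t}\le C e^{\gamma\delta(t-t')}\|F\|_{k,p,t'}.$$
\end{lem}

\begin{proof}
Consider first the flow $\Psi_\tau$ of $V_0$, with $v_0$ in place of $\bar v$. It acts on the tangent bundle. It also acts on \eqref{bundle}, by
$$(X,\sigma)\mapsto\big(\nabla\Psi_\tau X,\ \sigma+X\cdot\nabla\log(v_0\circ\Psi_\tau/v_0)\big).$$
Both cocycles extend continuously to $\R^3\cup\{\infty\}$ and are trivial at $\infty$. For a continuous linear cocycle over a compact space, the uniform exponential growth rate is the supremum of the top Lyapunov exponents of the ergodic measures \cite{Sch}.

Meridian planes are invariant. By the Poincar\'e-Bendixson theorem, every ergodic measure is therefore carried by a fixed point or a periodic orbit. On a periodic orbit the monodromy fixes $V_0$ and $e_\theta$ and has determinant $1$, so the exponents vanish. They also vanish on the elliptic circle. At $x_\pm$ they are at most $a$ in modulus on the tangent bundle, by \eqref{saddle}. On \eqref{bundle} the vector $X$ is horizontal at $x_\pm$, and the exponents are $\pm a/2$ and $0$. Thus, for every $\gamma'>0$, the two cocycles are bounded by $C_{\gamma'}e^{(a+\gamma')|\tau|}$ and $C_{\gamma'}e^{(a/2+\gamma')|\tau|}$.

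Fix a large $\tau_0$. For small $\delta$ the same bounds, with doubled constants, hold for $\Phi_{-\tau_0/\delta}$. Apply the chain rule over this time step. The terms in which all derivatives fall on $F$ are controlled by these bounds, and the growth of $K$ and $R$ cancels $e^{a\tau_0}$ and $e^{a\tau_0/2}$. Every other term has a spare factor $K^{-1}$ or $R^{-1}$. One step therefore costs at most $C_{\gamma',k}e^{k\gamma'\tau_0}+C_{\tau_0}/\lambda$. This is less than $e^{\gamma\tau_0}$ if $k\gamma'<\gamma$, $\tau_0$ is large and $\delta$ is small. Iteration finishes the proof.
\end{proof}

We denote by $\Op^m$ any pseudodifferential operator whose symbol is bounded in $S^m_{1,0}$ uniformly in $\delta$. It may act on real and imaginary parts separately. Let $2\le p<\infty$. Commuting with the vector fields shows that $\Op^0$ is bounded for $\|\cdot\|_{k,p,t}$. Splitting at frequency $1/\sigma$, and then using $R^{-1}\le\delta^3$, gives
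\begin{equation}\label{smoothing}
\begin{aligned}
\|\Op^{-1}F\|_p&\lesssim\sigma\|F\|_p+\sigma^{-1/2}\|F\|_2\qquad(0<\sigma<1),\\
\|\Op^{-1}F\|_{k,p,t}&\lesssim\delta^3\|F\|_{k,p,t}+\delta^{-2}\|F\|_2 .
\end{aligned}
\end{equation}

\subsection{Linearization around the ring}
Let $\cG=(e^{\bar\phi}-\Delta)^{-1}=J^{-2}+\delta^2\Op^{-4}$. The linearized system is
\begin{equation}\label{lin}
\partial_t\rho+\dv(\rho\bar u+\bar nu)=G,\qquad Du+u\cdot\nabla\bar u+\nabla\cG\rho=F.
\end{equation}
Put $U=(J^{-1}\rho,u)$, $S=(J^{-1}G,F)$, $\omega=\curl u$ and $w=J^{-1}(\rho+i\dv u)$. We recover $U$ from $w$ and $\omega$, up to a smoothing term, by
\begin{equation}\label{recover}
u=J^{-2}(u-\nabla\dv u+\curl\omega).
\end{equation}
Let $B=-\partial_i\bar u_l\,\partial_i\partial_lJ^{-2}=\delta\Op^0$. Symbolic calculus and \eqref{recover} give
$$[\bar u\cdot\nabla,J^{-1}]J=B+\delta\Op^{-1},\qquad J^{-1}(\partial_i\bar u_l\,\partial_lu_i)=B\operatorname{Im}w+\delta\Op^{-1}(U,\omega).$$
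The term $\partial_i\bar u_l\,\partial_lu_i$ occurs twice in the equation for $\dv u$. Hence the main part of $Dw-iw$ is $Bw-2iB\operatorname{Im}w=B\overline w$. This term is nonresonant, and the substitution $w^\sharp=w-\frac i2B\overline w$ removes it:
\begin{equation}\label{wsharp}
Dw^\sharp-iw^\sharp=\delta^2\Op^0U+\delta\Op^{-1}\omega+\Op^{-1}U+\Op^0S.
\end{equation}
We first record a rough estimate. Fix $2\le p<\infty$ and put $|F|_k=\|F\|_{H^k}+\delta^2\|F\|_{W^{k,p}}$.

\begin{lem}\label{rough}
Solutions of \eqref{lin} satisfy, for $t\ge t_0$,
$$|U(t)|_k\le Ce^{C\delta(t-t_0)}|U(t_0)|_k+C\int_{t_0}^te^{C\delta(t-t')}|S(t')|_k\,dt'.$$
This uses only that $\bar u=O(\delta)$ and $\bar n-1,\bar\phi=O(\delta^2)$ with all derivatives.
\end{lem}

\begin{proof}
For $\delta=0$ the evolution of $U$ is unitary, so the $H^k$ energy estimate has rate $C\delta$. For the $W^{k,p}$ part we use \eqref{wsharp} and $D(J^{-1}\omega)=\delta\Op^0U+\Op^0S$. We conclude by \eqref{recover} and by \eqref{smoothing} with $\sigma=\delta$.
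\end{proof}

Now suppose that the solution and the sources are axisymmetric without swirl. Put $q=\omega_\theta/r-\bar q\rho$ and $H=(\curl F)_\theta/r-\bar qG$. Since $\bar u\cdot\nabla\bar q=0$, we have
\begin{equation}\label{q}
\partial_tq+\dv(q\bar u)+\bar nu\cdot\nabla\bar q=H.
\end{equation}
If $q(0)$ and $H$ are supported in the \emph{core} $\{r^2\bar v\ge\kappa\}$, so is $q(t)$. The next lemma is our key linear estimate.

\begin{lem}\label{sharp}
Under these symmetry and support assumptions, for $k\ge0$, $2\le p<\infty$ and $t\le T$,
\begin{multline*}
\|(U,q)(t)\|_2+\|(U,q)(t)\|_{k,p,t}\lessapprox\|(U,q)(0)\|_2+\|(U,q)(0)\|_{k,p,0}\\
+\sup_{t'\le t}\big(\|(S,H)(t')\|_2+\|(S,H)(t')\|_{k,p,t'}\big).
\end{multline*}
\end{lem}

\begin{proof}
Fix $\gamma>0$ and an interval $[0,t_0]\subset[0,T]$, over which all suprema are taken. Constants may depend on $\gamma$, and $o(1)$ refers to $\delta\to0$. Let $U_\flat=(J^{-1}\rho,\mathbb Qu)$ be the acoustic part. We have $\mathbb Pu=\cB(q+\bar q\rho)=\cB q+O(\delta\|U\|_2)$ in $L^2$. Put
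$$\cX_1=\sup e^{-\gamma\delta t}\|U_\flat\|_2,\qquad\cX_2=\sup e^{-\gamma\delta t}\|q\|_2,\qquad\cX=\cX_1+\cX_2,$$
and $\fd=\|(U,q)(0)\|_2+\delta^{-1}\sup\|(S,H)\|_2$. The letter $\cC$ denotes compact operators on $L^2$ which do not depend on $\delta$.

\underline{Step 1. Local decay.} We claim that
\begin{equation}\label{rage}
\delta\int_{(t-1/\delta)_+}^t\|\cC U_\flat\|_2\,dt'\le o(1)\,e^{\gamma\delta t}(\cX+\fd).
\end{equation}
The free acoustic group $e^{t\mathcal A}$ is unitary with absolutely continuous spectrum. By the RAGE theorem \cite[Theorem XI.115]{RSi}, $\ell^{-1}\int_0^\ell\|\cC e^{t\mathcal A}g\|_2dt\to0$ as $\ell\to\infty$, uniformly for $\|g\|_2\le1$. On an interval of length $\ell$, the function $U_\flat$ differs from a free wave by $O(\delta\ell e^{\gamma\delta t}(\cX+\fd))$ in $H^{-1}$. Also $\|\cC g\|_2\le\sigma\|g\|_2+C_\sigma\|g\|_{H^{-1}}$ for every $\sigma>0$. Summing over such intervals, with $\ell$ large and $\sigma$ small, proves \eqref{rage}.

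\underline{Step 2. Stability of the core.} On axisymmetric functions put $\cT_\delta=\delta^{-1}\bar u\cdot\nabla$, $\cT_0=V_0\cdot\nabla$ and $\cC_0q=-\nabla(f(\psi_0))\cdot\cB(\mathbf 1_{B_2}q)$. We claim that, uniformly for small $\delta$,
\begin{equation}\label{core}
\|e^{\tau(\cC_0-\cT_\delta)}\|_{L^2\to L^2}\lesssim e^{\gamma\tau/2},\qquad\tau\ge0 .
\end{equation}

Suppose first that $(\mu+\cT_0)q=\cC_0q$ with $\operatorname{Re}\mu>0$. Then $q$ is supported in $\{\psi_0\ge\kappa\}$. Let $-\Delta_5\varphi=q$. The equation becomes $\mu q+\cT_0(q-\Theta\varphi)=0$. Therefore $q=f'(\psi_0)g$, where $\mu g=-\cT_0(g-r^2\varphi)$ on $\{\psi_0\ge\kappa\}$. Pair the last equation with $f'(\psi_0)(g-r^2\varphi)$ and take real parts. Since $\int qr^2\overline\varphi\,dx$ is real, we obtain
$$\int f'(\psi_0)|g|^2dx=\int f'(\psi_0)\,g\,r^2\overline\varphi\,dx=\int|\nabla\varphi|^2r^2dx.$$
The Cauchy-Schwarz inequality gives $\int|\nabla\varphi|^2dy\le\int\Theta|\varphi|^2dy$. Moreover $\cT_0r^2=-2r^2\partial_3v_0$, so
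$$\mu\int q\,dy=-2\int(-\Delta_5\varphi-\Theta\varphi)\,\partial_3v_0\,dy=0.$$
By Lemma \ref{hill}(2), $\varphi$ is a multiple of $\partial_3v_0$. Then $q=\Theta\varphi$, and hence $\mu q=0$.

By the Fredholm alternative, $I-\cC_0(\mu+\cT_0)^{-1}$ is invertible for $\operatorname{Re}\mu\ge\gamma/2$. By the Riemann-Lebesgue lemma the inverse is uniformly bounded there. The groups $e^{-\tau\cT_\delta}$ are uniformly bounded, and they converge strongly with their adjoints as $\delta\to0$. Since $\cC_0$ is compact, $\cC_0e^{-\tau\cT_\delta}$ converges in norm. So the bound on the inverse persists for small $\delta$.

If $q(\tau)=e^{\tau(\cC_0-\cT_\delta)}q(0)$, the Laplace transform of $\cC_0q$ is
$$(I-\cC_0(\mu+\cT_\delta)^{-1})^{-1}\cC_0(\mu+\cT_\delta)^{-1}q(0).$$
The Paley-Wiener theorem gives $\|e^{-\gamma\tau/2}\cC_0q\|_{L^2_\tau L^2_x}\lesssim\|q(0)\|_2$. Duhamel's formula now yields \eqref{core}.

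\underline{Step 3. The $L^2$ estimate.} Let $\tilde q=q+\bar n\nabla\bar q\cdot\nabla J^{-2}\rho$. Since $u+J^{-2}\nabla\dv u=\mathbb Pu+J^{-2}\mathbb Qu$, equation \eqref{q} gives
$$D\tilde q=\delta\cC_0\tilde q+\delta\cC U_\flat+O\big(\delta^2\|(U,q)\|_2+\|(S,H)\|_2\big).$$
By \eqref{rage} and \eqref{core}, $\cX_2\le o(1)\cX+C\fd$.

Next let $e=\|w^\sharp\|_2^2+\|J^{-1}\mathbb Qu\|_2^2\sim\|U_\flat\|_2^2$. The term $\Op^{-1}U$ in \eqref{wsharp} has the form $-iJ^{-3}\rho+\delta\cC U+O(\delta^2\|U\|_2)$. Its part of size $\delta$ is compact because it has order $-1$ and its coefficients decay at infinity. In the same way,
$$(\partial_t-2\delta\partial_3)J^{-1}\mathbb Qu=-\nabla J^{-3}\rho+\delta\cC U+O(\delta^2\|U\|_2+\|S\|_2).$$
The two terms containing $J^{-3}\rho$ cancel in $e'$, up to $\delta$ times a compact form. Hence
$$|e'|\lesssim\|U\|_2\big(\delta\|\cC U_\flat\|_2+\delta\|q\|_2+\delta^2\|U\|_2+\|S\|_2\big).$$
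Integration gives $\cX_1^2\lesssim\fd^2+\cX(o(1)\cX+\cX_2+\fd)$. Therefore $\cX\lesssim\fd$.

\underline{Step 4. Derivatives.} We have $\Op^{-1}\omega=\Op^{-1}q+\delta\Op^0U$. Put
$$\Xi=\|(w^\sharp,\delta q)\|_{k,p,t}+\delta^{-4}\|(U,q)\|_2.$$
By \eqref{smoothing} and \eqref{recover}, $\|U\|_{k,p,t}\lesssim\Xi$. By \eqref{wsharp} and \eqref{q},
$$\|(Dw^\sharp-iw^\sharp,\ \delta Dq)\|_{k,p,t}\lesssim\delta^2\Xi+\|(S,H)\|_{k,p,t}.$$
Lemma \ref{transport}, Step 3 and Gronwall's inequality give the assertion with the factor $C\delta^{-C}e^{2\gamma\delta t}$. This suffices, because $\gamma$ is arbitrary and $\delta T\lesssim\log(1/\alpha)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

The theorem will follow from the next statement.

\begin{prop}\label{main}
For small $\delta$ there are data in $\cU$ with $\|(n_0-1,u_0)\|_{\cH^s_\beta}\le C\delta$ and $T^*\le T+1$. The constant $C$ does not depend on the function $N$.
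\end{prop}

We write $F=\cO(A)$ if $\|\cZ^IF(t)\|_p\lessapprox A(t)$ for all $I$ and all $2\le p<\infty$. The case $p=\infty$ then follows from $\|F\|_\infty\lesssim K^{3/p}\|F\|_{1,p,t}$.

\subsection{Capture of a linear wave}
From now on $x_+$ denotes the stagnation point of $\bar u$ on the axis near $e_3$. Choose a radial $\sigma_*\in C_c^\infty$ with $|\nabla|\sigma_*(0)\ne|\nabla|\sigma_*(e_3)$. Let $(\rho_1,u_1)$ solve \eqref{lin} with $F=G=0$ and
$$\rho_1(0)=0,\qquad u_1(0)=(\nabla\sigma_*)(\lambda(x-x_+)).$$
By Lemma \ref{sharp}, $(U_1,q_1)=\cO(1)$ and $\|(U_1,q_1)\|_4\lessapprox\lambda^{-3/4}$. In particular $\rho_1=\cO(K)$.

\begin{lem}\label{lower}
If $t\le T$ and $\sin t=1$, then $\|\rho_1(t)\|_\infty\gtrapprox K(t)$.
\end{lem}

\begin{proof}
Let $L=\log(1/\alpha)\le\log^2(1/\delta)$. We use
$$\|\Op^0F\|_\infty\lesssim L\|F\|_\infty+\alpha^{10}\|F\|_{C^1},\qquad\|\Op^{-1}F\|_\infty\lesssim\|F\|_4 .$$
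By \eqref{recover} and \eqref{wsharp},
$$\|Dw^\sharp-iw^\sharp\|_\infty\lesssim\delta^2L^2\|w^\sharp\|_\infty+\lambda^{-1/2}.$$
Since $T\lesssim L/\delta$, it follows that, uniformly in $x$,
$$w(t,\Phi_tx)=e^{it}w(0,x)+o(1)=-ie^{it}(|\nabla|\sigma_*)(\lambda(x-x_+))+o(1).$$
So the values of $J^{-1}\rho_1=\operatorname{Re}w$ at $x_+$ and at $\Phi_t(x_++e_3/\lambda)$ differ by an amount of order one. By \eqref{saddle}, these points are at distance $O(1/K(t))$. Thus $\|\nabla J^{-1}\rho_1\|_\infty\gtrsim K$, and $\|\rho_1\|_\infty\gtrsim K/L$.
\end{proof}

We now tune the amplitude so that the wave will break with a nonzero speed. Let $t_*$ be the first time at which
$$\alpha\|\rho_1(t)/\bar n\|_\infty=1+t/T.$$
By Lemma \ref{lower} and $\rho_1=\cO(K)$, this time exists and $1\lessapprox\alpha K(t_*)\lessapprox1$. Put
$$\eta=\pm\frac{\alpha}{1+t_*/T},\qquad\fj=1-\eta\rho_1/\bar n,$$
with the sign chosen so that $\fj(t_*,y_*)=0$ at some point $y_*$. On $[0,t_*]$ we have
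\begin{equation}\label{j}
\fj\ge\frac{t_*-t}{2T},\qquad D\fj=\eta\dv u_1+O(\alpha^{1/2}),\qquad|\fj|+|D\fj|+|D^2\fj|\lessapprox1 .
\end{equation}
In particular $D\fj(t_*,y_*)\le-1/(2T)$.

Let $c>0$ be a small constant, to be fixed in Subsection 3.3. Define $t_1<t_2<t_*$ by
$$\alpha K(t_1)=\alpha^c,\qquad t_2=t_*-\varsigma,\qquad\varsigma=\alpha^{c/10}.$$
Following the trajectory of $\bar u$ through $y_*$ backwards, we find a point at which
\begin{equation}\label{transversal}
\fj(t_2)\lessapprox\varsigma,\qquad-D\fj(t_2)\gtrapprox1 .
\end{equation}

\subsection{The weakly nonlinear stage}
On $[0,t_1]$ we use the approximate solution
\begin{equation}\label{expansion}
(\bar n,\bar u,\bar\phi)+\sum_{i=1}^{i_0}\eta^i(\rho_i,u_i,\phi_i).
\end{equation}
Here $\phi_i=\cG(\rho_i-e_i)$, where $e_i$ is the coefficient of $\eta^i$ in $e^{\bar\phi}(e^\varphi-1-\varphi)$ with $\varphi=\sum\eta^l\phi_l$. For $i\ge2$, the pair $(\rho_i,u_i)$ solves \eqref{lin} with zero data and
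$$G_i=-\sum_{0<l<i}\dv(\rho_lu_{i-l}),\qquad F_i=-\sum_{0<l<i}u_l\cdot\nabla u_{i-l}+\nabla\cG e_i .$$
The corresponding source in \eqref{q} is
$$H_i=-\sum_{0<l<i}\big(\dv(q_lu_{i-l})+\rho_lu_{i-l}\cdot\nabla\bar q\big),$$
and it is supported in the core. Each source costs one derivative. So Lemma \ref{sharp} gives, by induction,
\begin{equation}\label{Ui}
(S_i,H_i)=\cO(K^{i-1}),\qquad(U_i,q_i,J\phi_i)=\cO(K^{i-1}).
\end{equation}
The residual of \eqref{expansion} is therefore $\lessapprox\alpha^{ci_0}$ in $L^2$.

Fix $\beta'\in(\beta,\frac32)$ and $k$ with $(1-\beta/\beta')(k-1)\ge s$. The integer $i_0$ is chosen after all other constants. We write $O(\alpha^*)$ for a power of $\alpha$ whose exponent tends to infinity with $i_0$. Lemma \ref{stability} applies to \eqref{expansion} with $A=\alpha^{-C}$, where $C$ does not depend on $i_0$. Hence the exact solution $(n^\natural,u^\natural)$ with data $(\bar n,\bar u+\eta u_1(0))$ exists on $[0,t_1]$. It equals \eqref{expansion} up to $O(\alpha^*)$ in $\cH^{k-1}$.

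We now make the state at time $t_1$ analytic. First, we replace the ring by its smooth truncation to frequencies $\lesssim\alpha^{-c}$, keeping the notation $\bar n,\bar u,\bar\phi,D$. This changes the ring by $O(\alpha^\infty)$ in every Sobolev space. The identities above thus remain true up to $O(\alpha^\infty)$. The fields $Z_l$ and the functions $U_i$ are left unchanged. The new ring is holomorphic in a strip of width $\alpha^c$, and it has the same bounds there. By the three lines theorem its residuals are $O(\alpha^\infty)$ in that strip.

Second, with $g=J^{-2}(n^\natural(t_1)-\bar n)$ and the operator $\cM$ of Lemma \ref{regular}, we put
\begin{equation}\label{newdata}
\tilde\rho=\cM g-\dv\cM\nabla g,\qquad\tilde u=\cM(u^\natural(t_1)-\bar u).
\end{equation}
The three functions to which $\cM$ is applied are $\cO(\alpha)+O(\alpha^*)$. By Lemma \ref{regular} and interpolation, $(\bar n+\tilde\rho,\bar u+\tilde u)$ equals \eqref{expansion} at time $t_1$ up to $O(\alpha^*)$ in $\cH^k$.

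Let $(n,u)$ be the exact solution which takes this value at time $t_1$. This is the solution that will collapse. By Lemma \ref{stability}, applied backwards, it exists on $[0,t_1]$, and
$$(n,u)(0)-(\bar n,\bar u+\eta u_1(0))=O(\alpha^*)\quad\text{in }\cH^{k-1}.$$
The same difference is $O(\alpha^{-C})$ in $\cH^0_{\beta'}$, with $C$ independent of $i_0$. To see this, apply \eqref{weighted} forwards to $(n^\natural,u^\natural)$, then the weighted bound for $\cM$, and then \eqref{weighted} backwards. By interpolation the difference is $O(\alpha)$ in $\cH^s_\beta$ if $i_0$ is large. The wave $\eta u_1(0)$ has norm $O(\alpha\lambda^s)=O(\alpha^{9/10})$. Back in the original frame we obtain
\begin{equation}\label{size}
\|(n_0-1,u_0)\|_{\cH^s_\beta}\le C\delta .
\end{equation}

\subsection{The fully nonlinear stage}
We work on $[t_1,t_*]$, where $\delta(t_*-t_1)\lesssim c\log(1/\alpha)$. Fix a large $p$ in the norms $|\cdot|_k$. The letter $P$ denotes any quantity bounded by $\alpha^{-C/p-C_pc}$, with $C$ independent of $p$ and $c$. Only finitely many such constants occur. We choose $p$ large and then $c<1/p$ small, so that always $P\le\alpha^{-1/100}$.

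\subsubsection{Lagrangian formulation}
Let $m$ solve $\partial_tm+\dv(m\bar u)=0$ with $m(t_1)=\bar n+\tilde\rho$. We describe a flow by a displacement $\xi$ from the motion of the ring:
\begin{equation}\label{lagr}
X=y+\xi(t,y),\qquad n\circ X=\frac m{\det\nabla X},\qquad u\circ X=DX,\qquad\phi\circ X=\bar\phi+\chi .
\end{equation}
The continuity equation holds automatically. The other two equations become
\begin{equation}\label{LEP}
\begin{aligned}
\nabla(\bar\phi+\chi)+(\nabla X)^TD^2X&=0,\\
\dv\big((\adj\nabla X)D^2X\big)+e^{\bar\phi+\chi}\det\nabla X&=m,
\end{aligned}
\end{equation}
with $\xi=0$ and $D\xi=\tilde u$ at time $t_1$. We write $W=(\xi,\chi)$.

For $\zeta\in\mathbb C^7$ with $|\zeta|:=\max|\zeta_l|<2$, put
\begin{equation}\label{Y}
Y_\zeta=\alpha^{2/3}\sum_{l=1}^4\zeta_lZ_l+\alpha(\zeta_5,\zeta_6,\zeta_7),\qquad\Gamma_\zeta(t)=\Phi_{t-t_1}\circ(\mathrm{id}+Y_\zeta)\circ\Phi_{t_1-t}.
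\end{equation}
The flow $\Phi_{t-t_1}$ of the truncated ring is holomorphic in a strip of width $1/P$. So $\Gamma_\zeta$ is well defined and holomorphic in $\zeta$, and $\|\Gamma_\zeta-\mathrm{id}\|_{C^2}\le P\alpha^{2/3}$. For real $\zeta$ we write $F^\zeta=F\circ\Gamma_\zeta$. This composition commutes with $D$.

The two equations \eqref{LEP} are identities between $1$-forms and between $3$-forms. Their pull-backs by $\Gamma_\zeta$ have the same form, with $X$, $\bar\phi$, $m$ replaced by $\Gamma_\zeta+\xi^\zeta$, $\bar\phi^\zeta$, $m^\zeta\det\nabla\Gamma_\zeta$. Separating the linear, constant and nonlinear parts in $W^\zeta$, we write them as
$$\mathcal L_\zeta W^\zeta=\mathcal S_\zeta+\cN_\zeta(W^\zeta).$$
This equation makes sense for complex $\zeta$.

\subsubsection{Linear estimates}
For $k=0,1$ put $[W]_k=|(\xi,D\xi,D^2\xi,\chi)|_k$. For right sides $(F,G)$ put
\begin{align*}
[F,G]_1&=|(F,\curl F,G)|_0,\\
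[F,G]_0&=\inf\big\{|(F_1,F_2,G_1,G_2)|_0:\ F=F_1+\nabla F_2,\ G=G_1+\dv G_2\big\}.
\end{align*}

\begin{lem}\label{Llin}
For $k=0,1$, the problem $\mathcal L_\zeta W=(F,G)$ with $\xi(t_1)=0$ and $D\xi(t_1)$ given has a unique solution, and
$$\sup_t\,[W]_k\le P\big(|D\xi(t_1)|_k+\sup_t\,[F,G]_k\big).$$
The solution operator is holomorphic in $\zeta$.
\end{lem}

\begin{proof}
Consider first the model problem
$$D^2\xi+\nabla\chi=F,\qquad\dv D^2\xi+\dv\xi+\chi=G.$$
It is equivalent to $\chi=J^{-2}(G-\dv F-\dv\xi)$ and
$$D^2\xi-\nabla J^{-2}\dv\xi=F':=J^{-2}(F+\curl\curl F-\nabla G).$$
We have $|F'|_k\lesssim[F,G]_k$. The pair $\rho=-\dv\xi$, $u=D\xi-\xi\cdot\nabla\bar u$ solves \eqref{lin} with $(\bar n,\bar\phi)$ replaced by $(1,0)$. Its sources are $-\dv(\xi\dv\bar u)$ and $F'-\xi\cdot\nabla(\bar u\cdot\nabla\bar u)$. Lemma \ref{rough} and the transport equation for $\xi$ bound $|u|_k+\delta|\xi|_k$. They give
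$$[W(t)]_k\lesssim[F,G]_k(t)+\delta^{-1}e^{C\delta(t-t_1)}|D\xi(t_1)|_k+\delta^{-1}\int_{t_1}^te^{C\delta(t-t')}[F,G]_k\,dt'.$$

Let $b$ denote a component of $(\xi,D^2\xi,\chi)$. In the first equation, $\mathcal L_\zeta$ differs from the model by terms $A\nabla b$ and $b\nabla A$. In the second it differs by terms $A\,\partial b$ and $Ab$. In all of them $A=O(\delta^2)$ in $C^1$. The difference is thus at most $C\delta^2[W(t)]_k$ in the norm $[\cdot,\cdot]_k$. The resulting Volterra series converges and only changes the constant in $e^{C\delta(t-t_1)}$.
\end{proof}

Up to $O(\alpha^\infty)$, the source $\mathcal S_\zeta$ consists of the $3$-form $\tilde\rho\,dy$, transported by the ring and pulled back. Pull-backs commute with the exterior derivative. So \eqref{newdata} and Lemma \ref{regular} give
\begin{equation}\label{source}
[\mathcal S_\zeta]_0+|\tilde u^\zeta|_0\le P\alpha,\qquad|\zeta|<2 .
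\end{equation}

\subsubsection{Nonlinear estimates}
If $W^\zeta$ extends holomorphically to $|\zeta|<\varrho$, we put
$$\|W\|_{k,\varrho}=\sup_{t,\,|\zeta|<\varrho}[W^\zeta(t)]_k .$$
Let $h=\alpha^{1/p}$, and let $b$ be a component of $(\xi,D\xi,D^2\xi,\chi)^\zeta$. Put $\hat b=b\circ\Phi_{t-t_1}$ and $\zeta'=(\zeta_5,\zeta_6,\zeta_7)$. The chain rule for real $\zeta$ and analytic continuation give
$$\nabla\hat b=\alpha^{-1}(I+\nabla Y_\zeta)^T\nabla_{\zeta'}\hat b,\qquad Z_l\cdot\nabla_{\zeta'}\hat b=\alpha^{1/3}\partial_{\zeta_l}\hat b .$$
At each point choose a plane orthogonal to $\nabla\bar v$, and let $E(t,y)$ be its image under the differential of $\Phi_{t-t_1}$. Let $\nabla_E$ be the gradient along $E$. For $|\zeta|<\varrho-h$, Cauchy's estimates give
\begin{equation}\label{cauchy}
\big|(b,\ \alpha^{2/3}\nabla_Eb,\ \alpha\nabla b)\big|_0+\big\|(b,\ \alpha^{2/3}\nabla_Eb,\ \alpha\nabla b)\big\|_\infty\le P\|W\|_{0,\varrho}.
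\end{equation}
For the $L^\infty$ bounds we applied $\|F\|_\infty\lesssim\alpha^{-3/p}\|(F,\alpha\nabla F)\|_p$ to $b$ and $\nabla_\zeta b$. In the same way $\|\nabla b\|_\infty\le P\|W\|_{1,\varrho}$, and higher derivatives cost fixed powers of $\alpha$.

\begin{lem}\label{null}
Suppose that $\|W\|_{0,\varrho},\|\tilde W\|_{0,\varrho}\le P\alpha$. Put $W'=W-\tilde W$ and $\cN'=\cN_\zeta(W^\zeta)-\cN_\zeta(\tilde W^\zeta)$. Then, for $|\zeta|<\varrho-h$,
$$[\cN']_1\le P\alpha^{1/3}\|W'\|_{1,\varrho}+P\alpha^{-2/3}\|W'\|_{0,\varrho},\qquad[\cN']_0\le P\alpha\|W'\|_{1,\varrho}.$$
\end{lem}

\begin{proof}
By \eqref{cauchy}, the components of $W$ and $\tilde W$ satisfy
$$|b|\le P\alpha,\qquad|\nabla_Eb|\le P\alpha^{1/3},\qquad|\nabla b|\le P.$$
The nonlinearity of the first equation is $-\sum_iD^2\xi_i\nabla\xi_i$, and its curl is $-\sum_i\nabla D^2\xi_i\times\nabla\xi_i$. In the second equation, $\dv((\adj\nabla X)D^2X)$ is the sum of the three Jacobians obtained by replacing one $X_i$ with $D^2X_i$. So the nonlinear terms there are, up to factors bounded in $C^1$, of three kinds:
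\begin{itemize}
\item Jacobians in which at least two entries are components $b$;
\item products of $e^\chi-1$ with Jacobians in which at least one entry is a component of $\xi$;
\item the term $e^\chi-1-\chi$.
\end{itemize}
The remaining entries of the Jacobians are components of $\Gamma_\zeta$ or $D^2\Gamma_\zeta$. Since the normal parts of two gradients are parallel,
$$|\nabla b_1\times\nabla b_2|\lesssim|\nabla_Eb_1||\nabla b_2|+|\nabla b_1||\nabla_Eb_2|.$$
Together with \eqref{cauchy}, this proves the first estimate for the curl and for the terms of the first kind. All other terms contain an undifferentiated factor and obey better bounds.

Every term of $\cN'$ contains one factor from $W'$ and at least one factor $b$ from $W$ or $\tilde W$. If $b$ is undifferentiated, the second estimate is immediate. Otherwise we use
$$A\nabla b=\nabla(Ab)-b\nabla A$$
in the first equation, and
$$A\nabla b\cdot(\nabla b_1\times\nabla b_2)=\dv(Ab\,\nabla b_1\times\nabla b_2)-b\nabla A\cdot(\nabla b_1\times\nabla b_2)$$
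in the second. No second derivatives appear, and we gain the factor $|b|\le P\alpha$.
\end{proof}

\subsubsection{An exponentially accurate solution}
Put $W_0=0$ and solve
$$\mathcal L_\zeta W_{i+1}^\zeta=\mathcal S_\zeta+\cN_\zeta(W_i^\zeta),\qquad\xi^\zeta_{i+1}(t_1)=0,\quad D\xi^\zeta_{i+1}(t_1)=\tilde u^\zeta.$$
By uniqueness, for real $\zeta$ the solution is the composition of the solution at $\zeta=0$ with $\Gamma_\zeta$. So the notation is consistent. Set
$$d_i=\|W_{i+1}-W_i\|_{1,1-ih}+\alpha^{-5/6}\|W_{i+1}-W_i\|_{0,1-ih}.$$
By \eqref{source}, Lemma \ref{Llin} and \eqref{cauchy}, we have $\|W_1\|_{0,2}\le P\alpha$ and $d_0\le P$. As long as the iterates have size $P\alpha$ at level $k=0$, Lemmas \ref{Llin} and \ref{null} give
$$d_{i+1}\le P\alpha^{1/6}d_i .$$
The first step shows that $W_2$ has size $P\alpha$. The later increments add up to at most $\alpha^{5/6}\sum_{i\ge2}d_i\le\alpha$. So the induction closes, with a factor $P$ independent of $i$.

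We stop after $\lfloor1/(2h)\rfloor$ steps, call the result $W$, and set $\zeta=0$. The residual in \eqref{LEP} is the difference of the last two nonlinearities. By Lemma \ref{null} and Cauchy's estimates, it is at most
\begin{equation}\label{residual}
\exp(-\alpha^{-1/p})\quad\text{in }H^1.
\end{equation}
Each Sobolev norm of $W$ is bounded by a power of $1/\alpha$, and
\begin{equation}\label{close}
\|(\xi-\xi_1,\ D\xi-D\xi_1)\|_{W^{1,\infty}}\le P\alpha^{1/6}.
\end{equation}

\subsection{Formation of the singularity}
We compare $W_1$ with the linear wave. Put
$$\rho^L=m-\bar n-\dv(\bar n\xi_1),\qquad u^L=D\xi_1-\xi_1\cdot\nabla\bar u .$$
These are the linearizations of \eqref{lagr}. So they solve \eqref{lin} with sources $O(\alpha^\infty)$ and with data $(\tilde\rho,\tilde u)$ at time $t_1$. For $i\ge2$, continue $U_i$ beyond $t_1$ with its sources switched off. By \eqref{Ui} and Lemma \ref{sharp}, it remains $\cO(K(t_1)^{i-1})$. Lemma \ref{rough} controls the effect of the $O(\alpha^*)$ error in the data. Hence
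$$(J^{-1}\rho^L,u^L)=\eta U_1+\cO(\alpha^{1+c})+O(\alpha^*),$$
where the last term is measured in $H^3$. Since $\alpha K\lessapprox1$ on $[t_1,t_*]$, we get in $L^\infty$
\begin{equation}\label{compare}
\rho^L=\eta\rho_1+O(\alpha^{c/2}),\qquad\nabla u^L=\eta\nabla u_1+O(\alpha^{c/2}),\qquad m-\bar n=O(\alpha^{c/2}).
\end{equation}
The last bound holds at time $t_1$ and is preserved by transport.

Let $\nu$ be a unit normal to $E$, and put $u'=D\xi-\xi\cdot\nabla\bar u$. By \eqref{cauchy},
$$\nabla\xi=g\otimes\nu+O(P\alpha^{1/3}),\qquad\nabla u'=g'\otimes\nu+O(P\alpha^{1/3}),\qquad|g|+|g'|\le P.$$
With \eqref{close} and \eqref{compare} this gives
\begin{equation}\label{det}
\det\nabla X=1+\dv\xi+O(P\alpha^{1/3})=\fj+O(\alpha^{c/2}),\qquad g'\otimes\nu=\eta\nabla u_1+O(\alpha^{c/2}).
\end{equation}
By \eqref{j}, $\varsigma\lessapprox\det\nabla X\lessapprox1$ on $[t_1,t_2]$. Since $\xi$ is bounded, $X$ is a diffeomorphism of $\R^3$. So \eqref{lagr} defines an approximate solution $(n^a,u^a,\phi^a)$ on $[t_1,t_2]$.

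We have $\nabla DX=\nabla\bar u\,\nabla X+\nabla u'+O(P\alpha)$ and $\nu^T\adj(I+g\otimes\nu)=\nu^T$. Therefore
$$(\nabla u^a)\circ X=\nabla\bar u+\frac{g'\otimes\nu+O(P\alpha^{1/3})}{\det\nabla X}.$$
The main term has rank one, and $|g'|\lessapprox1$ by \eqref{det}. Hence, on $[t_1,t_2]$,
\begin{equation}\label{upper}
\|n^a\|_\infty+\|\nabla u^a\|_\infty+\|\adj\nabla u^a\|_\infty\lessapprox\varsigma^{-1}.
\end{equation}
Taking the trace and using \eqref{j} and \eqref{transversal}, we also obtain
\begin{equation}\label{large}
\sup(-\dv u^a(t_2))\gtrapprox\varsigma^{-1}.
\end{equation}

The Sobolev norms of the approximate solution are bounded by powers of $1/\alpha$. Its residual in \eqref{IEP} is bounded in $L^2$ by such a power times \eqref{residual}. By \eqref{upper}, we may take $A=\exp(\alpha^{-c/5})$ in Lemma \ref{stability}. Since $c<1/p$, the lemma applies. Thus the exact solution $(n,u)$ exists on $[t_1,t_2]$, and it is $O(\alpha^\infty)$-close to $(n^a,u^a)$ in $\cH^3$.

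At time $t_2$ the exact solution therefore satisfies \eqref{upper}, \eqref{large} and $\log\cY\lesssim\log(1/\alpha)$. As $\varsigma$ is a fixed positive power of $\alpha$, this state is supercritical. Together with \eqref{size} and Lemma \ref{criterion}, this proves Proposition \ref{main}.

\subsection{Localization and lifespan}
Compactly supported smooth perturbations with $\int(n_0-1)=0$ are dense in $\cH^s_\beta$. Indeed, a bump of unit mass and radius $\ell$ has norm $O(\ell^{\beta-3/2})$. Since $\cU$ is open, the data in Proposition \ref{main} may be taken in this class.

Let $\vartheta(\delta)\delta^{-1}\log(1/\delta)$ be the infimum of the lifespans of all such data in $\cU$ of size at most $2C\delta$. We have shown that $\vartheta\lesssim N$ for every sufficiently slowly growing function $N$. If $\vartheta\to\infty$ along a sequence, we could choose $N\le\sqrt\vartheta$ on that sequence, which is a contradiction. So $\vartheta$ is bounded. After rescaling $\delta$ by a constant, this is the upper bound for $T^*$. The lower bound follows from \eqref{energy} and the Sobolev embedding. Theorem \ref{thm1} is proved.

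\section{Proof of Theorem \ref{thm2}}

We know that $\cU$ is open and that its elements collapse. Let $(n^g,u^g,\phi^g)$ be any global solution. Let $(n^c,u^c,\phi^c)$ be a solution from Theorem \ref{thm1}, with data in $\cU$ of size $\delta$ and with lifespan $T^*$. All norms in \eqref{super} are bounded on $[0,T^*]$ for the global solution. By Lemma \ref{criterion} we can fix $t_0<T^*$ with the following properties:
\begin{itemize}
\item $(n^c,u^c)(t_0)$ is supercritical;
\item $\Lambda^c(t_0)$ exceeds $\Lambda^g(t_0)$ and the three $L^\infty$ norms in \eqref{super} of the global solution;
\item $\log(\cY^c+\cY^g)<(\Lambda^c)^{1/6}$ at time $t_0$.
\end{itemize}

For $x_0\in\R^3$ consider the superposition
$$(n^a,u^a,\phi^a)=(n^g,u^g,\phi^g)+(n^c-1,u^c,\phi^c)(\cdot-x_0).$$
Let $|x_0|\to\infty$. On $[0,t_0]$ the norms of the superposition stay bounded, and $n^a$ stays bounded below. Its residual consists of products of a fixed function and a translated one, both decaying at infinity. So the residual tends to zero in $L^2$, uniformly in time.

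By Lemma \ref{stability}, the exact solution with data $(n^a,u^a)(0)$ exists on $[0,t_0]$, and its distance from $(n^a,u^a)$ in $\cH^3$ tends to zero. At time $t_0$, each supremum in \eqref{super} tends to the larger of its values for the two solutions. Moreover $\cY\le\cY^c+\cY^g+o(1)$. Hence the exact solution is supercritical at time $t_0$ when $|x_0|$ is large.

We have found a point of $\cU$ within distance $\delta$ of $(n^g,u^g)(0)$, for arbitrarily small $\delta$. Thus all global data lie in $\partial\cU$. The boundary of an open set is closed and nowhere dense, and Theorem \ref{thm2} follows.

\section{Proof of Theorem \ref{thm3}}

Suppose that such a sequence exists. The uniform bound on $\dv u^\varepsilon$ gives uniform positive upper and lower bounds for $n^\varepsilon$ on $[0,T^*]$. So $\phi^\varepsilon$ is bounded in $L^\infty$ and in $H^4$. Each $(n^\varepsilon,u^\varepsilon,\phi^\varepsilon)$ solves the pressureless system up to the residual $\varepsilon\nabla\mathsf P(n^\varepsilon)/n^\varepsilon$, which is $O(\varepsilon)$ in $L^2$. For small $\varepsilon$, Lemma \ref{stability} shows that the pressureless solution exists on the closed interval $[0,T^*]$. This contradicts its collapse.

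\section{Appendix}

\subsection{Energy and stability estimates}
Put $\rho=n-1$ and $\mathfrak a=\|(\rho,\nabla u,\phi)\|_\infty$. The pressureless system reads
$$\partial_t\rho+\dv u=-\dv(\rho u),\qquad\partial_tu+\nabla J^{-2}\rho=-u\cdot\nabla u+\nabla J^{-2}(e^\phi-1-\phi).$$
The left side conserves $\|(J^{k-1}\rho,J^ku)\|_2$. Suppose that $\|\phi\|_\infty\le A_0$, and allow constants to depend on $k$ and $A_0$. Elliptic regularity gives $\|\phi\|_{H^{k+1}}\lesssim\|\rho\|_{H^{k-1}}$. The standard product and commutator estimates then yield
\begin{equation}\label{energy}
\Big|\frac d{dt}\|(\rho,u)\|_{\cH^k}\Big|\le C\mathfrak a\,\|(\rho,u)\|_{\cH^k}.
\end{equation}
This also holds for $k=0$. Indeed, with $g=J^{-2}\rho$,
\begin{equation}\label{Hminus}
\Big|\int g\dv(\rho u)\Big|=\Big|\int(g-\Delta g)\,u\cdot\nabla g\Big|\lesssim\|\nabla u\|_\infty\|\rho\|^2_{H^{-1}}.
\end{equation}
Suppose now that $\mathfrak a+\|u\|_\infty\lesssim\delta$. We multiply the three equations by $\langle\delta x\rangle^\beta$ and repeat the estimate for $k=0$. Each derivative of the weight gains a factor $\delta$. Hence
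\begin{equation}\label{weighted}
\|\langle\delta x\rangle^\beta(\rho,u)(t)\|_{\cH^0}\le Ce^{C\delta|t-t'|}\|\langle\delta x\rangle^\beta(\rho,u)(t')\|_{\cH^0}.
\end{equation}

\begin{lem}\label{stability}
For $k\ge4$ and $A_0>0$ there is $C$ with the following property. Let $(n^a,u^a,\phi^a)$ solve the pressureless system on a compact interval $I$, up to residuals bounded by $\fr$ in $L^\infty_tL^2_x$. Assume that $n^a>0$ and $\|\phi^a\|_\infty\le A_0$. Let $A\ge2$ be an upper bound for
$$|I|,\quad\|1/n^a\|_\infty,\quad\|(n^a-1,u^a)\|_{\cH^k},\quad\|\phi^a\|_{H^k},\quad\exp\int_I\|(n^a-1,\nabla u^a,\phi^a)\|_\infty dt.$$
At one endpoint of $I$ take data of $\cH^k$ norm at most $A$, within distance $\fr$ of $(n^a,u^a)$ in $\cH^0$. If $\fr\le A^{-C}$, then the exact solution exists on $I$. It stays within distance $A^C\fr^{1/k}$ of $(n^a,u^a)$ in $\cH^{k-1}$.
\end{lem}

\begin{proof}
Denote the differences by $\rho',u',\phi'$. We make the bootstrap assumption $\|(\rho',\nabla u',\phi')\|_\infty\le1/(2A)$. Then \eqref{energy} bounds the exact solution by a fixed power of $A$ in $\cH^k$. Testing the difference of the Poisson equations with $\phi'$ gives $\|\phi'\|_{H^1}\lesssim\|\rho'\|_{H^{-1}}+\fr$. The nonlinear terms in the equations for the differences are
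$$\dv(\rho'u^a+\rho u'),\qquad u\cdot\nabla u'+u'\cdot\nabla u^a,\qquad\nabla J^{-2}(e^\phi-e^{\phi^a}-\phi').$$
Using \eqref{Hminus}, we obtain
$$\Big|\frac d{dt}\|(\rho',u')\|_{\cH^0}\Big|\lesssim\big(\|(n^a-1,\nabla u^a,\phi^a)\|_\infty+A^{-1}\big)\|(\rho',u')\|_{\cH^0}+\fr .$$
So $\|(\rho',u')\|_{\cH^0}$ is at most $\fr$ times a fixed power of $A$. Interpolation gives the stated bound and improves the bootstrap assumption.
\end{proof}

\subsection{Analytic regularization}
Let $Y_\zeta$ be as in \eqref{Y}, and let $c\le1/10$.

\begin{lem}\label{regular}
There is a linear operator $\cM$, bounded on $L^2(\langle x\rangle^{2\beta}dx)$ for $0\le\beta<\frac32$, with the following properties.

(1) For $2\le p<\infty$, the map $\zeta\mapsto(\cM F)\circ(\mathrm{id}+Y_\zeta)$ extends holomorphically to $|\zeta|<2$ with values in $L^p$. Its norm is $O(\|F\|_p)$. In particular $\|\cM F\|_{H^k}\lesssim\alpha^{-k}\|F\|_2$.

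(2) If $F=\cO(1)$ at time $t_1$, then $\|\cM F-F\|_2=O(\alpha^\infty)$.
\end{lem}

\begin{proof}
Let $\ell=\alpha^{1/3}$, and let $G_\ell$ be the Gaussian on $\R^3$ of mass one and width $\ell$. Let $\Upsilon$ be a real function on $\R^7$ whose Fourier transform belongs to $C_c^\infty$ and equals $1$ near the origin. Define
$$\cM F(x)=\iint G_\ell(x-x')\,\Upsilon(\sigma)\,F(x+Y_\sigma(x'))\,d\sigma\,dx'.$$
For real $\zeta$, a translation in $\sigma$ gives
$$\cM F(x+Y_\zeta(x))=\iint G_\ell(x+Y_\zeta(x)-x')\,\Upsilon(\sigma-\zeta-e)\,F(x+Y_\sigma(x'))\,d\sigma\,dx',$$
where $e=(0,\alpha^{-1}(Y_\zeta(x)-Y_\zeta(x')))\in\R^4\times\R^3$. The kernel is entire in $\zeta$. For $|\zeta|<2$ we have $|e|\lesssim|x-x'|/\ell$, and $\Upsilon$ is of exponential type. So the kernel is bounded by $C_iG_{2\ell}(x-x')\langle\sigma\rangle^{-i}$ for every $i$. Since $|Y_\sigma|\lesssim\ell|\sigma|$, we have
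$$\int G_{2\ell}(y-Y_\sigma(x')-x')\,dx'\lesssim\langle\sigma\rangle^3 .$$
Schur's test now gives (1) and the weighted bound.

For (2), expand $F(x+Y_\sigma(x'))$ in $\sigma$ by Taylor's formula, with a remainder of order $i$. All moments of $\Upsilon$ of positive order vanish, so only the remainder contributes to $\cM F-F$. For $|\sigma|=1$ we write, at a point $y$,
$$Y_\sigma(x')\cdot\nabla=Y_\sigma(y)\cdot\nabla+\big(Y_\sigma(x')-Y_\sigma(y)\big)\cdot\nabla .$$
The last coefficient is $O(\alpha|y-x'|/\ell)$. At time $t_1$ we have $\alpha K=\alpha^c$ and $\alpha^{2/3}R=\alpha^{2/3}(\lambda K)^{1/2}\le\alpha^c$. A derivative $Y_\sigma(x')\cdot\nabla$ falling on a coefficient gains at least $\alpha^{1/3}$. Therefore
$$|(Y_\sigma(x')\cdot\nabla)^iF(y)|\lesssim\alpha^{ci}\Big\langle\frac{y-x'}\ell\Big\rangle^i\sum_{|I|\le i}|\cZ^IF(y)|.$$
Schur's test gives $\|\cM F-F\|_2\lessapprox\alpha^{ci}$, and $i$ is arbitrary.
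\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
S. Angenent, Nonlinear analytic semiflows, {\it Proc. Roy. Soc. Edinburgh Sect. A}, {\bf 115}, 91-107 (1990).

\bibitem{BCK}
J. Bae, J. Choi and B. Kwon, Formation of singularities in plasma ion dynamics, {\it arXiv:2012.09657}.

\bibitem{BKK}
J. Bae, Y. Kim and B. Kwon, Delta-shock for the pressureless Euler-Poisson system, {\it arXiv:2407.15669}.

\bibitem{BM}
O. B\"uhler and M. E. McIntyre, Wave capture and wave-vortex duality, {\it J. Fluid Mech.}, {\bf 534}, 67-95 (2005).

\bibitem{Da}
J. M. Dawson, Nonlinear electron oscillations in a cold plasma, {\it Phys. Rev.}, {\bf 113}, 383-387 (1959).

\bibitem{EJW}
L. Ertzbischoff, C. Jurja and K. Widmayer, Global dynamics in the 3D pressureless Euler-Poisson system for ions, {\it arXiv:2606.19177}.

\bibitem{Gr}
E. Grenier, On the nonlinear instability of Euler and Prandtl equations, {\it Comm. Pure Appl. Math.}, {\bf 53}, 1067-1091 (2000).

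\bibitem{G}
Y. Guo, Smooth irrotational flows in the large to the Euler-Poisson system in $\R^{3+1}$, {\it Comm. Math. Phys.}, {\bf 195}, 249-265 (1998).

\bibitem{GP}
Y. Guo and B. Pausader, Global smooth ion dynamics in the Euler-Poisson system, {\it Comm. Math. Phys.}, {\bf 303}, 89-125 (2011).

\bibitem{IL}
A. D. Ionescu and V. Lie, Long term regularity of the one-fluid Euler-Maxwell system in 3D with vorticity, {\it arXiv:1611.03756}.

\bibitem{LLS}
D. Lannes, F. Linares and J.-C. Saut, The Cauchy problem for the Euler-Poisson system and derivation of the Zakharov-Kuznetsov equation, {\it Progr. Nonlinear Differential Equations Appl.}, {\bf 84}, 181-213 (2013).

\bibitem{Ni}
W.-M. Ni, On the existence of global vortex rings, {\it J. Anal. Math.}, {\bf 37}, 208-247 (1980).

\bibitem{No}
J. Norbury, A steady vortex ring close to Hill's spherical vortex, {\it Proc. Cambridge Philos. Soc.}, {\bf 72}, 253-284 (1972).

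\bibitem{RS}
R.-O. Radu and N. Stevenson, Smooth and swirling steady vortex rings near the Hill-Norbury family, {\it arXiv:2609.22513}.

\bibitem{RSi}
M. Reed and B. Simon, {\it Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press (1979).

\bibitem{Ro}
O. S. Rozanova, On the behavior of multidimensional radially symmetric solutions of the repulsive Euler-Poisson equations, {\it arXiv:2201.11099}.

\bibitem{Sch}
S. J. Schreiber, On growth rates of subadditive functions for semiflows, {\it J. Differential Equations}, {\bf 148}, 334-350 (1998).

\bibitem{Sid}
T. Sideris, Formation of singularities in three-dimensional compressible fluids, {\it Comm. Math. Phys.}, {\bf 101}, 475-485 (1985).

\bibitem{Song}
Z. Song, High Mach number limit for the 3D Euler-Poisson equations of ion dynamics, {\it arXiv preprint} (June 2026).

\bibitem{Sun}
C. Sun, Large time existence of Euler-Korteweg equations and two-fluid Euler-Maxwell equations with vorticity, {\it arXiv:2008.08354}.

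\bibitem{Wan}
Y.-H. Wan, Variational principles for Hill's spherical vortex and nearly spherical vortices, {\it Trans. Amer. Math. Soc.}, {\bf 308}, 299-312 (1988).

\bibitem{ZF}
V. Zheligovsky and U. Frisch, Time-analyticity of Lagrangian particle trajectories in ideal fluid flow, {\it J. Fluid Mech.}, {\bf 749}, 404-430 (2014).

\end{thebibliography}
\end{document}
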